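\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\rank}{rank}

\title{K-polystable limits of Fano hypersurfaces and their singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

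\begin{document}

\begin{abstract}
A K-polystable limit of smooth cubic hypersurfaces is again a cubic. We show that in high degree K-polystability gives no comparable control, however large the dimension. Every klt cone that is a graded limit of complete intersections occurs as a transversal singularity of a K-polystable limit of smooth hypersurfaces, in every sufficiently large degree $d$ and every dimension $n\ge d-1$. Already in degree twelve, and in every dimension at least $99$, some K-polystable limit is not a weighted complete intersection.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The K-stable smooth Fano hypersurfaces of degree $d$ in $\PP^{n+1}$ have a projective compactification whose points are K-polystable Fano varieties \cite{Xu25}. Beyond degree three, little is known about its boundary (see \cite[Section 1]{CDG26}). For cubics the boundary consists of cubics. The boundary points found for quartic threefolds in \cite{ACKP} are not quartics, but they are weighted complete intersections. One would expect the picture to be simplest when $n$ is large compared with $d$, since smooth varieties of bounded degree and large dimension are complete intersections \cite{Har74}.

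This raises two questions. For fixed $d$ and large $n$, is every K-polystable limit of smooth hypersurfaces a weighted complete intersection? More generally, which singularities do such limits have? We answer the first question in the negative. We answer the second, up to a smooth factor and with $d$ allowed to vary, at all points where the limit of the hyperplane class is Cartier. Our main result is the following; the terminology is fixed in Section \ref{sec:background}.

\begin{thm}\label{thm:main}
Let $V$ be a klt cone that is a limit of complete intersections. Then there is an integer $d_0$ such that, for every $d\ge d_0$ and every $n\ge d-1$, there is a Fano variety $X$ of dimension $n$ with the following properties.
\begin{enumerate}[(i)]
\item $X$ is a limit of smooth hypersurfaces of degree $d$.
\item $X$ is K-polystable.
\item At some point where the hyperplane class is Cartier, $X$ is analytically isomorphic to $V\times\A^{n-\dim V}$ at the origin.
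\end{enumerate}
\end{thm}

No stability is required of $V$, and no divisibility is required of $d$. The theorem applies to the cone over any klt Fano degeneration of a smooth complete intersection (Proposition \ref{prop:back}), for instance over the degenerations of $\PP^2$ classified in \cite{HP10}. This gives the following characterization.

\begin{cor}\label{cor:main}
Consider singularities up to a smooth factor, at points where the hyperplane class is Cartier. Then a singularity occurs on a K-polystable limit of smooth hypersurfaces if and only if it occurs on some klt Fano limit of smooth complete intersections.
\end{cor}

For one particular cone we can make the degree small and explicit.

\begin{thm}\label{thm:twelve}
Suppose that $d=12$ and $n\ge99$, or that $d\ge18$ is divisible by $6$ and $n\ge 6d/5$. Then there is a K-polystable limit of smooth hypersurfaces of degree $d$ and dimension $n$ that is neither a local complete intersection nor a weighted complete intersection.
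\end{thm}

For $d=12$ this limit is the subvariety of $\PP(1^{n+2},4^3)$, with coordinates $x$ and $z=(z_1,z_2,z_3)$, given by
\[
\rank M(x)\le1,\qquad M(x)\,z=0,\qquad z_1z_2z_3+G(M(x))=g_0(x).
\]
Here $M(x)$ is a $2\times3$ matrix of Fermat quadrics, $g_0$ is a Fermat form of degree twelve, these seven forms use disjoint sets of variables, and $G$ is a general sextic.

\vspace{2mm}
\noindent{\bf Main idea of the proof of Theorem \ref{thm:main}.}
We compare the stability of three objects: a log pair on the fixed cone $V$, a log pair on a product $W=V\times\A^j$, and the variety $X$. After adding variables, $V$ is a limit of affine spaces with coordinates $v_1,\dots,v_k$. We choose one more function $v_0$, of degree $d$, and set each $v_i$ equal to a Fermat form in its own block of new variables. The result is the cone over $X$. It is a limit of hypersurfaces because $v_1,\dots,v_k$ can be eliminated on the generic fiber.

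\vspace{2mm}
\noindent{\bf The $V$--$W$--$X$ correspondence.}
The cone over $X$ is a crepant abelian cover of a pair on $W$. That pair is obtained from a pair $(V,\sum c_i\dv v_i)$ by adding one variable at a time, and each step preserves K-stability (Proposition \ref{prop:step}). The coefficients $c_i$ are determined by the sizes of the blocks. Once the degrees of the $v_i$ are large, the sizes can be chosen so that the pair on $V$ has a small boundary and is close to a klt log Calabi--Yau pair. It is then K-stable however unstable $V$ itself may be (Section \ref{sec:proof}).

\vspace{2mm}
\noindent{\bf Earlier work.}
The description of the limits of cubics is due to \cite{OSS16,LX19,Liu22} in dimensions two to four. In higher dimensions it is due to Kong--Shen--Zhao--Zhao and to Pan--Wu; see \cite{LX26}, which gives another proof and also studies limits of quartics of large dimension.

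Abelian covers were used for Fermat-type varieties in \cite{AGP06}. Adding a pure power to an equation is known to preserve K-polystability under suitable hypotheses \cite[Theorem 5.1]{LZ22}, \cite[Theorem 1.7]{CDG26}. Proposition \ref{prop:step} is a version of that idea for pairs, and it rests on the cone construction of \cite{LL19} and \cite[Proposition 2.11]{LZh22}. Lemma \ref{lem:remove} is the degeneration technique of Mori \cite{Mor75}. Interpolation with a log Calabi--Yau pair is standard \cite{ADL24}. The Pfaffian degeneration behind Theorem \ref{thm:twelve} is classical and appears already for trigonal curves of genus five. Our contribution is to realize all these degenerations on K-polystable limits of hypersurfaces, in a degree that does not depend on the dimension.

\subsection*{Organization of the paper}
Section \ref{sec:background} fixes notation and states the results on K-stability that we use. Section \ref{sec:construction} constructs $X$ and its smoothing. Section \ref{sec:stability} transfers stability from $V$ to $X$, and Section \ref{sec:proof} proves the results above. Section \ref{sec:questions} lists what remains open. Appendix \ref{app} contains the computation needed for Theorem \ref{thm:twelve}.

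\section{Background and notations}\label{sec:background}

We work over $\CC$, with the following conventions.
\begin{enumerate}
\item[(N1)] $\cO$ is the local ring of a smooth curve at a closed point, $\tau$ is a uniformizer, and $K$ is the fraction field.
\item[(N2)] A \emph{Fano variety} is a klt projective variety with ample anticanonical class. It is a \emph{limit of smooth hypersurfaces} (resp.\ \emph{complete intersections}) if it is the special fiber of a flat projective $\mathcal X\to\Spec\cO$, with $K_{\mathcal X}$ being $\Q$-Cartier, whose generic fiber is a smooth hypersurface (resp.\ complete intersection) in projective space. Its \emph{hyperplane class} is the specialization of that of the generic fiber.
\item[(N3)] A \emph{cone} is $V=\Spec R$, where $R=\bigoplus_{\ell\ge0}R_\ell$ is a finitely generated normal graded domain of dimension at least two with $R_0=\CC$. Its vertex is $o$. Functions and divisors on $V$ keep their names on $V\times\A^j$.
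\item[(N4)] A \emph{weighted complete intersection} is always well formed: it is the $\Proj$ of a positively graded complete intersection ring on whose spectrum $\Gm$ acts freely in codimension one.
\item[(N5)] Two germs agree \emph{up to a smooth factor} if they become analytically isomorphic after taking products with smooth germs.
\end{enumerate}

\subsection{Cone pairs and their valuations}

A \emph{cone pair} $(V,\Delta)$ is a cone with an effective $\Gm$-invariant $\Q$-divisor such that $K_V+\Delta$ is $\Q$-Cartier. Its \emph{quotient pair} $(\Proj R,\bar\Delta)$ is defined by requiring that $K_{\Proj R}+\bar\Delta$ pull back to $K_V+\Delta$ on $V\setminus\{o\}$. We recall the standard dictionary between the two; see \cite{Kol04} and \cite[Chapter 6]{Xu25}.

Let $\Val(V)$ be the set of $\Q$-valued $\Gm$-invariant valuations of $\CC(V)$ that are divisorial or zero. We do not require them to have a center on $V$. For $q\in\Q$, the \emph{twist} $w_q$ of $w$ is given by $w_q(g)=w(g)+q\ell$ for $g\in R_\ell$. We call $w$ \emph{trivial} if it is a twist of the zero valuation. Every nontrivial $w$ has a unique \emph{normalized} twist, namely one that has a center on $V\setminus\{o\}$. Restriction to $\Proj R$ identifies the normalized nontrivial valuations with the $\Q$-valued divisorial valuations of $\Proj R$.

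Let $\eta$ be a homogeneous generator of $\cO_V(m(K_V+\Delta))$ for some $m>0$. We set $A_\Delta(\ord_E)=1+\frac1m\ord_E(\eta)$ and extend this to $\Val(V)$ by homogeneity. This is the usual log discrepancy when the valuation has a center on $V$. We write $A$ for $A_\Delta$ when $\Delta=0$, and we put
\[
a(V,\Delta)=\frac{\deg\eta}{m},\qquad
S(w)=\lim_{\substack{\ell\to\infty\\ R_\ell\ne0}}\frac{1}{\ell\dim R_\ell}\sum_{\lambda}\lambda\dim\operatorname{gr}_w^\lambda R_\ell .
\]
The number $a(V,\Delta)/\dim V$ is the \emph{slope} of the pair. Twisting by $q$ adds $q\,a(V,\Delta)$ to $A_\Delta$ and adds $q$ to $S$. Hence
\[
\beta_\Delta(w)=A_\Delta(w)-a(V,\Delta)\,S(w)
\]
is invariant under twisting. The pair $(V,\Delta)$ is klt if and only if $a(V,\Delta)>0$ and $A_\Delta(w)>0$ for all normalized nontrivial $w$. In that case the quotient pair is log Fano, and $\beta_\Delta$ is its $\beta$-invariant.

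\subsection{The relevant K-stability}

We call a cone pair \emph{K-stable}, \emph{K-polystable} or \emph{K-semistable} if it is klt and its quotient pair has that property. A \emph{weight valuation} of a torus is one that assigns to each semi-invariant function its weight under a fixed rational cocharacter.

\begin{thm}\label{thm:known}
Let $(V,\Delta)$ be a cone pair with $a(V,\Delta)>0$.
\begin{enumerate}[(i)]
\item \cite{Fuj19,Li17,BX19} The pair is K-stable if and only if $\beta_\Delta(w)>0$ for all nontrivial $w$. If it is klt, it is K-semistable if and only if $\beta_\Delta\ge0$.
\item \cite{BX19} If the pair is K-stable, its quotient pair has a finite automorphism group. If it is K-polystable, $w$ is nontrivial and $\beta_\Delta(w)=0$, then $w$ restricts to a weight valuation of a nontrivial $\Gm$-action on the quotient pair.
\item \cite{Zhu21} Suppose that the pair is klt and that an algebraic group $\Gamma$ acts on it, preserving the grading. If $\beta_\Delta\ge0$ on $\Gamma$-invariant valuations, the pair is K-semistable. If moreover $\Gamma$ is a torus containing the grading and equality holds among them only for weight valuations of $\Gamma$, the pair is K-polystable.
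\item \cite[Theorem 1.2]{LZ22} For a finite Galois crepant morphism of log Fano pairs, the source is K-polystable if and only if the target is.
\item \cite{BLX22} K-semistability is an open condition in $\Q$-Gorenstein families of log Fano pairs.
\end{enumerate}
\end{thm}

The first assertion of (i) needs no klt hypothesis. Indeed $S(w)\ge0$ for normalized $w$, so $\beta_\Delta(w)>0$ implies $A_\Delta(w)>0$.

\subsection{Limits of complete intersections}

\begin{defi}
A cone $V=\Spec R$ is a \emph{limit of complete intersections} if there is a finitely generated flat graded $\cO$-algebra $\mathcal R$ with $\mathcal R_0=\cO$ such that
\[
\mathcal R/\tau\mathcal R\cong R,\qquad \mathcal R\otimes K\cong K[y_1,\dots,y_p]/(q_1,\dots,q_c),
\]
where the $y_j$ have positive degrees and $q_1,\dots,q_c$ is a homogeneous regular sequence. If $c=0$, we call $V$ a \emph{limit of affine spaces}.
\end{defi}

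If $c=0$, we multiply each $y_j$ by a power of $\tau$ so that it lies in $\mathcal R\setminus\tau\mathcal R$. We call the resulting nonzero elements $v_1,\dots,v_k$ of $R$ the \emph{limit coordinates}. Here $k=\dim V$. They need not generate $R$.

\begin{lem}\label{lem:gor}
Let $V$ be a klt cone that is a limit of affine spaces, with limit coordinates of degrees $e_1,\dots,e_k$. Then $V$ is Gorenstein and $a(V,0)=e_1+\dots+e_k$.
\end{lem}

\begin{proof}
The ring $R$ is a Cohen--Macaulay domain with Hilbert series $\prod(1-t^{e_i})^{-1}$. By \cite[Theorem 4.4]{Sta78} it is Gorenstein, and its canonical module is generated in degree $\sum e_i$.
\end{proof}

\section{From cones to hypersurfaces and back}\label{sec:construction}

\subsection{Removing the equations}

\begin{lem}\label{lem:remove}
If $V$ is a limit of complete intersections with equations $q_1,\dots,q_c$, then $V\times\A^c$ is a limit of affine spaces, where the new coordinates have the degrees of the $q_i$.
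\end{lem}

\begin{proof}
Choose homogeneous $z_1,\dots,z_t\in K[y]$ of positive degree whose images generate $\mathcal R$ over $\cO$. We include among them a nonzero multiple of each $y_j$, so that $K[z]=K[y]$. Let $\rho_1,\dots,\rho_m$ be homogeneous generators of the kernel of $\cO[Z_1,\dots,Z_t]\to\mathcal R$. Then $\rho_j(z)=\sum_iq_i\,h_{ij}(z)$ for some $h_{ij}\in K[Z]$. Choose $\mu$ such that $\tau^{\mu-1}h_{ij}\in\cO[Z]$ for all $i$ and $j$, and put
\[
s_i=\tau^{-\mu}q_i,\qquad \mathcal P=\cO[z_1,\dots,z_t,s_1,\dots,s_c]\subset K[y].
\]
The algebra $\mathcal P$ is flat over $\cO$, and $\mathcal P\otimes K=K[y]$. Since $\rho_j(z)\in\tau\mathcal P$, there is a graded surjection $R[S_1,\dots,S_c]\to\mathcal P/\tau\mathcal P$. Both sides have the Hilbert series of $K[y]$, because the $q_i$ form a regular sequence. So the surjection is an isomorphism.
\end{proof}

\subsection{Fermat extensions}\label{sec:fermat}

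Throughout this subsection we fix the following data:
\begin{itemize}
\item a klt cone $V=\Spec R$ that is a limit of affine spaces, with limit coordinates $v_1,\dots,v_k$ of degrees $e_1,\dots,e_k\ge2$;
\item integers $d\ge4$ and $n\ge d-1$, and a nonzero element $v_0\in R_d$.
\end{itemize}
We put $e_0=d$, $a=e_1+\dots+e_k$ and
\[
\sigma=\frac{n+2-d}{n+1}\in(0,1).
\]
For $1\le i\le k$, let $N_i$ be the largest integer with $N_i(1-\sigma)<e_i-\sigma$. Let $N_0=n+2-\sum_{i\ge1}N_i$. Finally, set
\begin{equation}\label{eq:Delta}
\gamma_i=e_i-\sigma-N_i(1-\sigma)\quad(0\le i\le k),\qquad \Delta_V=\sum_{i=0}^k\frac{\gamma_i}{e_i}\dv v_i .
\end{equation}

\begin{lem}\label{lem:numbers}
The following hold.
\begin{enumerate}[(i)]
\item For $i\ge1$ we have $N_i\ge2$ and $0<\gamma_i\le1-\sigma$.
\item We have $0<\gamma_0<a$, and $(V,\Delta_V)$ is a cone pair of slope $\sigma$.
\item $N_0\ge2$ if and only if $\gamma_0<d-1$.
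\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from $e_i-\sigma-2(1-\sigma)=e_i-2+\sigma>0$ and the maximality of $N_i$. By the definition of $\sigma$ we have $d-\sigma=(n+2)(1-\sigma)$, so $\gamma_0=(1-\sigma)\sum_{i\ge1}N_i>0$. Summing \eqref{eq:Delta} over $i\ge1$ now gives
\[
a-\sum_{i\ge0}\gamma_i=\sigma k .
\]
With Lemma \ref{lem:gor}, this proves (ii). For (iii), write $\gamma_0=d-1-(N_0-1)(1-\sigma)$.
\end{proof}

\begin{defi}
Assume that $N_0\ge2$. Take $n+2$ variables $x_{ij}$ of degree one, where $0\le i\le k$ and $1\le j\le N_i$, and put $g_i=\sum_jx_{ij}^{e_i}$. The \emph{Fermat extension} of the data above is
\[
Y=\Spec R[x]/(v_0-g_0,\dots,v_k-g_k),\qquad X=\Proj \CC[Y].
\]
\end{defi}

We also need an intermediate cone. Let $W$ be the product of $V$ with an affine space having coordinates $s_{ij}$ of degree $e_i$, for $0\le i\le k$ and $1\le j<N_i$. Then $\dim W=n+1$. We put
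\begin{equation}\label{eq:DeltaW}
s_{iN_i}=v_i-\sum_{j<N_i}s_{ij},\qquad \Delta_W=\sum_{i=0}^k\sum_{j=1}^{N_i}\Bigl(1-\frac1{e_i}\Bigr)\dv s_{ij}.
\end{equation}

\begin{prop}\label{prop:geometry}
Assume that $N_0\ge2$.
\begin{enumerate}[(i)]
\item $Y$ is a Gorenstein cone of dimension $n+1$, with quotient pair $(X,0)$. The substitution $s_{ij}=x_{ij}^{e_i}$ defines a finite Galois crepant morphism $(Y,0)\to(W,\Delta_W)$.
\item $X$ is the special fiber of a flat projective family $\mathcal X\to\Spec\cO$, with $K_{\mathcal X}$ being $\Q$-Cartier, whose generic fiber is a smooth hypersurface of degree $d$.
\item An open subset of the chart $\{x_{01}\ne0\}\subset X$ has a smooth morphism to $V$ whose image contains $o$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) We have $\CC[Y]=\CC[W][x]/(x_{ij}^{e_i}-s_{ij})$. This ring is finite and free over $\CC[W]$, with an action of $\prod_i\mu_{e_i}^{N_i}$ whose ring of invariants is $\CC[W]$. In particular $\dim Y=n+1$. So the $k+1$ equations of $Y$ form a regular sequence on the Gorenstein variety $V\times\A^{n+2}$, and $Y$ is Gorenstein.

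Since $N_i\ge2$ and $v_i\ne0$, the divisors $\dv s_{ij}$ are reduced, prime and pairwise distinct. Hence $Y$ is regular in codimension one, and therefore normal. It is connected because it is positively graded, so it is a cone. The Hurwitz formula shows that the cover is crepant.

The group $\Gm$ acts freely on $Y$ outside $\{x=0\}$. That locus is a proper closed subset of $V$, while $\dim Y\ge2k+1$. So the quotient pair has no boundary.

(ii) Let $\mathcal R$ be the algebra that exhibits $V$ as a limit of affine spaces. Let $\tilde v_i\in\mathcal R$ be homogeneous lifts of the $v_i$ with $\mathcal R\otimes K=K[\tilde v_1,\dots,\tilde v_k]$. For a form $h\in\CC[x]$ of degree $d$, consider
\[
\mathcal X=\Proj\mathcal R[x]/(\tilde v_0-g_0-\tau h,\ \tilde v_1-g_1,\dots,\tilde v_k-g_k).
\]
The equations reduce modulo $\tau$ to a regular sequence, so $\mathcal X$ is flat over $\cO$ with special fiber $X$. Write $\tilde v_0=\Phi(\tilde v_1,\dots,\tilde v_k)$ for a polynomial $\Phi$ over $K$. The generic fiber is then the hypersurface
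\[
\Phi(g_1,\dots,g_k)-g_0-\tau h=0\quad\text{in }\PP^{n+1}_K .
\]
Forms with complex coefficients are Zariski dense among forms over $K$. So this hypersurface is smooth for general $h$.

The scheme $\mathcal X$ is normal because its fibers are. Its special fiber is prime and principal, so its class group is that of the generic fiber. As $n\ge3$, that group has rank one. Hence $K_{\mathcal X}$ is $\Q$-Cartier.

(iii) The map $(g_0,\dots,g_k)\colon\{x_{01}=1\}\to\A^{k+1}$ is smooth where all the $x_{i2}$ are nonzero. Its base change along $(v_0,\dots,v_k)\colon V\to\A^{k+1}$ is the projection from the chart $\{x_{01}\neq0\}$ of $X$ to $V$. A point over $o$ in the smooth locus is given by $x_{i1}=1$, $x_{i2}^{e_i}=-1$ and $x_{ij}=0$ for $j>2$.
\end{proof}

\subsection{The cone over a limit}

The next statement is standard; compare \cite[Theorem 3.1]{Liu22} for cubics.

\begin{prop}\label{prop:back}
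Let $Z$ be a Fano variety of positive dimension that is a limit of smooth complete intersections, and let $L$ be its hyperplane class. Then $\Spec\bigoplus_{\ell\ge0}H^0(Z,\ell L)$ is a klt cone and a limit of complete intersections.
\end{prop}

\begin{proof}
Let $\mathcal Z$ be the total space, and let $\mathcal L$ be the closure of a hyperplane section of the generic fiber. Since $Z$ is prime and principal, $-K_{\mathcal Z}\sim r\mathcal L$ for some $r>0$. Thus $\mathcal L$ is $\Q$-Cartier and ample, and the cone is klt because $-K_Z\sim rL$.

By inversion of adjunction $\mathcal Z$ is klt. So $\cO_{\mathcal Z}(\ell\mathcal L)$ is Cohen--Macaulay \cite[Corollary 5.25]{KM98}, and it restricts to $\cO_Z(\ell L)$. Kawamata--Viehweg vanishing gives $H^1(Z,\ell L)=0$ for $\ell\ge0$. Hence $\bigoplus H^0(\mathcal Z,\ell\mathcal L)$ reduces modulo $\tau$ to the section ring of $L$. Over $K$ it is the homogeneous coordinate ring of the complete intersection.
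\end{proof}

\section{K-stability of Fermat extensions}\label{sec:stability}

In this section we prove the following criterion.

\begin{thm}\label{thm:transfer}
In the setting of Section \ref{sec:fermat}, suppose that $N_0\ge2$ and that $(V,\Delta_V)$ is K-stable. Then $X$ is a K-polystable Fano variety.
\end{thm}

We begin with the product of a cone pair and a line. Its K-polystability is known \cite{LL19,LZh22}. We include the argument because we need to identify the valuations that give equality.

\begin{lem}\label{lem:product}
Let $(V,\Delta)$ be a K-stable cone pair of slope $\sigma\in(0,1)$. Let $v\in R_e$ be nonzero, with $e\ge1$ and $\Supp\dv v\subset\Supp\Delta$. Give the coordinate $s$ of $\A^1$ degree $e$, and put
\[
\Theta=\Delta+\Bigl(1-\frac\sigma e\Bigr)\dv s\quad\text{on }V\times\A^1 .
\]
Then $(V\times\A^1,\Theta)$ has slope $\sigma$ and $\beta_\Theta\ge0$. Moreover, $\beta_\Theta(w)>0$ whenever $w$ is nontrivial and $w(s)=w(v)$.
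\end{lem}

\begin{proof}
Let $k=\dim V$. The product pair is klt, and $a(V\times\A^1,\Theta)=\sigma k+\sigma$. So its slope is $\sigma$.

Let $\Gamma=\Gm^2$ act on the two factors. A $\Gamma$-invariant valuation has the form
\[
w\Bigl(\sum_jg_js^j\Bigr)=\min_j\bigl(u(g_j)+jt\bigr),\qquad u\in\Val(V),\ t\in\Q .
\]
For such a valuation, $A_\Theta(w)=A_\Delta(u)+\sigma t/e$. The part of $R[s]$ of degree $\ell$ is $\bigoplus_jR_{\ell-ej}s^j$. As $\ell$ grows, the ratio $\xi=ej/\ell$ is distributed with density $k(1-\xi)^{k-1}$, whose mean is $1/(k+1)$. Therefore
\[
(k+1)S(w)=kS(u)+\frac te,\qquad\text{and so}\qquad \beta_\Theta(w)=\beta_\Delta(u).
\]
This is nonnegative. It vanishes only when $u$ is trivial, that is, when $w$ is a weight valuation of $\Gamma$. By Theorem \ref{thm:known}(iii) the product pair is K-polystable. In particular $\beta_\Theta\ge0$ on all of $\Val(V\times\A^1)$.

Now let $w$ be any nontrivial valuation with $\beta_\Theta(w)=0$. By Theorem \ref{thm:known}(ii), it restricts to a weight valuation of a nontrivial $\Gm$-action $\rho$ on $(\Proj R[s],\bar\Theta)$. This action preserves every component of $\bar\Theta$. In particular it preserves $D=\{s=0\}\cong\Proj R$.

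Raise the coefficient of $D$ in $\bar\Theta$ to one. Adjunction on the cone shows that the resulting different on $D$ is $\bar\Delta$. So $\rho$ acts on the K-stable pair $(D,\bar\Delta)$, and hence it fixes $D$ pointwise. Since $\rho$ is nontrivial, its weight in the normal direction at a general point of $D$ is nonzero.

The divisor of the rational function $s/v$ is supported on $\bar\Theta$, so $s/v$ is semi-invariant under $\rho$. It vanishes along $D$, so its weight is nonzero. Thus $w(s)\ne w(v)$.
\end{proof}

\begin{prop}\label{prop:step}
Let $v\in R_e$ be nonzero, with $e\ge1$. Let $(V,\Delta+c\dv v)$ be a K-stable cone pair of slope $\sigma\in(0,1)$, where $\Delta\ge0$ and $c>0$. Suppose that
\[
c':=c+\frac{1-\sigma}{e}<1-\frac\sigma e .
\]
Give $s$ degree $e$. Then $V\times\A^1$ with the boundary
\[
\Delta'=\Delta+\Bigl(1-\frac1e\Bigr)\dv s+c'\dv(v-s)
\]
is a K-stable cone pair of slope $\sigma$.
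\end{prop}

\begin{proof}
Write $s_1=s$ and $s_2=v-s$, and put $b_1=1-1/e$, $b_2=c'$ and $b=1-\sigma/e$. Then
\begin{equation}\label{eq:b}
b_1<b,\qquad b_2<b,\qquad b_1+b_2=b+c .
\end{equation}
We have $R[s]=R[s_1]=R[s_2]$, so Lemma \ref{lem:product} applies to both boundaries
\[
\Theta_i=\Delta+c\dv v+b\dv s_i\qquad(i=1,2).
\]
By the last identity in \eqref{eq:b}, $\Delta'$ gives the same slope $\sigma$ as the $\Theta_i$.

Let $w$ be nontrivial. Choose $\{i,j\}=\{1,2\}$ with $w(s_i)\ge w(s_j)$. Since $v=s_1+s_2$, we also have $w(v)\ge w(s_j)$. As the slopes agree, \eqref{eq:b} gives
\begin{align*}
\beta_{\Delta'}(w)&=\beta_{\Theta_i}(w)+c\,w(v)+b\,w(s_i)-b_i\,w(s_i)-b_j\,w(s_j)\\
&=\beta_{\Theta_i}(w)+c\bigl(w(v)-w(s_j)\bigr)+(b-b_i)\bigl(w(s_i)-w(s_j)\bigr).
\end{align*}
All three terms are nonnegative. If the last two vanish, then $w(s_i)=w(v)$, and the first is positive by Lemma \ref{lem:product}. So $\beta_{\Delta'}(w)>0$, and Theorem \ref{thm:known}(i) applies.
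\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
We treat the indices $i=0,\dots,k$ in turn. For each $i$, we apply Proposition \ref{prop:step} successively to the $N_i-1$ functions
\[
v_i,\quad v_i-s_{i1},\quad\dots,\quad v_i-s_{i1}-\dots-s_{i,N_i-2}.
\]
After $j$ steps, the divisor of $v_i-s_{i1}-\dots-s_{ij}$ has coefficient
\[
\frac{\gamma_i+j(1-\sigma)}{e_i}=1-\frac1{e_i}-\frac{(N_i-1-j)(1-\sigma)}{e_i}.
\]
For $0\le j\le N_i-1$ this is positive and smaller than $1-\sigma/e_i$, so every step is allowed. For $j=N_i-1$ it equals $1-1/e_i$.

The final pair is therefore $(W,\Delta_W)$ of \eqref{eq:DeltaW}, and it is K-stable. By Proposition \ref{prop:geometry}(i), $(X,0)$ is a finite Galois crepant cover of its quotient pair. Hence $X$ is Fano, and it is K-polystable by Theorem \ref{thm:known}(iv).
\end{proof}

\section{The proof of the main theorem}\label{sec:proof}

It remains to make $(V,\Delta_V)$ K-stable. We first change the grading so that all homogeneous functions are mildly singular compared with their degrees.

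\begin{lem}\label{lem:regrade}
Let $V'$ be a klt cone that is a limit of affine spaces. Put $V=V'\times\A^1=\Spec R$ and $k=\dim V$. Then $V$ has a grading with the following properties.
\begin{enumerate}[(i)]
\item $V$ is a limit of affine spaces, and its limit coordinates have degree at least two.
\item $R_\ell\ne0$ for all large $\ell$.
\item For every nonzero homogeneous $g\in R$ and every divisorial valuation $w$ with a center on $V$,
\[
w(g)\le\frac{\deg g}{2k}\,A(w).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Divide the degrees on $V'$ by their greatest common divisor, and give the coordinate $u$ of $\A^1$ degree one. Call this the old grading. If $t$ is another variable of degree one, then $V$ is the chart $\{t\ne0\}$ of $\Proj R[t]$. The quotient pair of $(V\times\A^1,0)$ is log Fano and has no boundary on this chart. Its $\alpha$-invariant is positive \cite{BJ20}. By homogenizing, we obtain a constant $C$ such that
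\[
w(g)\le C\ell\,A(w)
\]
for every divisorial $w$ with a center on $V$ and every nonzero $g\in R$ whose terms have old degree at most $\ell$.

Choose an integer $e\ge\max(2,2kC)$. Multiply the degrees on $V'$ by $e$, and give $u$ degree $e+1$. Property (i) is clear. Property (ii) holds because $R$ is a domain and the new degrees have greatest common divisor one. An element of new degree $\ell$ has terms of old degree at most $\ell/e$, which gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may replace $V$ by its product with an affine space. By Lemma \ref{lem:remove}, we may therefore assume that $V$ is graded as in Lemma \ref{lem:regrade}. We keep the notation of Section \ref{sec:fermat}. The numbers $k$, $e_1,\dots,e_k$ and $a$ depend only on $V$.

First we choose $v_0$. Let $\ell_0$ be a common multiple of the degrees of a set of generators of $R$. For each residue class modulo $\ell_0$, fix a nonzero homogeneous element of $R$ whose degree lies in that class. Let $\ell_1$ be the largest of these degrees.

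Given $d>\ell_1$, let $G$ be the chosen element with $\deg G\equiv d$ modulo $\ell_0$. The space $R_{d-\deg G}$ has no base point on $V\setminus\{o\}$. By Bertini's theorem, a general element $F$ of it makes $(V\setminus\{o\},\dv F)$ log canonical. We take $v_0=FG$. For every normalized nontrivial $w$ we then have
\begin{equation}\label{eq:v0}
w(v_0)\le C_0\,A(w),\qquad\text{where } C_0=1+\frac{\ell_1}{2k}.
\end{equation}

Let $d_0$ be an integer larger than $\max(\ell_1,2C_0a)$, and let $d\ge d_0$ and $n\ge d-1$. Then $\gamma_0<a<d-1$, so $N_0\ge2$ by Lemma \ref{lem:numbers}.

Let $w$ be normalized and nontrivial. Lemma \ref{lem:regrade}(iii) gives $S(w)\le A(w)/2k$, and $w(v_i)/e_i\le A(w)/2k$ for $i\ge1$. Together with Lemma \ref{lem:numbers} and \eqref{eq:v0}, this gives
\begin{align*}
\beta_{\Delta_V}(w)&=A(w)-\sum_{i=1}^k\frac{\gamma_i}{e_i}\,w(v_i)-\sigma k\,S(w)-\frac{\gamma_0}{d}\,w(v_0)\\
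&\ge A(w)\Bigl(1-\frac{1-\sigma}{2}-\frac\sigma2-\frac{C_0a}{d}\Bigr)>0 .
\end{align*}
Thus $(V,\Delta_V)$ is K-stable. By Theorem \ref{thm:transfer}, the Fermat extension $X$ is a K-polystable Fano variety. Properties (i) and (iii) follow from Proposition \ref{prop:geometry}, since the hyperplane class is trivial on the chart $\{x_{01}\ne0\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
One implication is immediate. For the other, let $Z$ be a Fano limit of smooth complete intersections, and let $p\in Z$ be a point where $L$ is Cartier. The cone $V$ of Proposition \ref{prop:back} is a $\Gm$-torsor over a neighborhood of $p$. So, up to a smooth factor, the singularity $(Z,p)$ occurs in every neighborhood of the vertex of $V$. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twelve}]
Write $d=6e$. We use the cone $V$ of Appendix \ref{app}, graded by $\deg M_{ij}=e$ and $\deg z_j=2e$. Its limit coordinates are the six entries $M_{ij}$, and we take $v_0=F$. In the notation of the appendix, $\Delta_V=\Delta(b,c)$, where by Lemma \ref{lem:numbers}
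\[
0<b\le\frac{1-\sigma}{e},\qquad c=1-\frac\sigma e-b .
\]
The hypotheses give $\sigma>1/6$. So $c<1-1/d$, and hence $N_0\ge2$.

By Proposition \ref{prop:triangle}, the pair is K-stable if $c>\frac7{15}+\frac35b$, that is, if
\[
b<\frac13-\frac{5\sigma}{8e}.
\]
For this it suffices that $1-\frac38\sigma<\frac e3$. That inequality always holds for $e\ge3$. For $e=2$ it says that $\sigma>8/9$, which means $n\ge99$. Thus $X$ is a K-polystable limit of smooth hypersurfaces, and at some point $p$ it is analytically $V\times\A^{n-6}$.

By Lemma \ref{lem:pfaffian}, the germ $(X,p)$ is not a complete intersection, and its smooth locus has trivial local fundamental group. Suppose that $X$ were a weighted complete intersection. A slice of its affine cone would present $(X,p)$ as $U/\mu_r$, where $U$ is a complete intersection germ and $\mu_r$ acts freely in codimension one. Then $U$ is normal by Serre's criterion. By purity, $U\to(X,p)$ is \'etale over the smooth locus. So $r=1$ and $(X,p)$ is a complete intersection, which is a contradiction.
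\end{proof}

\begin{rmk}
The powers $V^j$ of the cone in Appendix \ref{app} are again klt limits of affine spaces. So for every $j$, in all large degrees and all Fano dimensions, some K-polystable limit of hypersurfaces has a point of embedding codimension $3j$ that needs $5j$ equations.
\end{rmk}

\begin{rmk}
In Proposition \ref{prop:geometry}(ii), the form $h$ can be chosen so that the generic fiber lies in any prescribed dense open set of hypersurfaces. In particular we may take it to be K-stable \cite{Zhu21}. By \cite{LWX19}, the varieties in Theorems \ref{thm:main} and \ref{thm:twelve} are then Gromov--Hausdorff limits of smooth K\"ahler--Einstein hypersurfaces.
\end{rmk}

\section{Further questions}\label{sec:questions}

Our construction says nothing about degrees below twelve, and we have no reason to think that twelve is optimal. Replacing $z_1z_2z_3$ by a nondegenerate quadratic form in $z$ gives a candidate of degree eight, whose stability we have not determined.

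\begin{que}
What is the smallest $d$ for which, in arbitrarily large dimension, some K-polystable limit of smooth hypersurfaces of degree $d$ is not a weighted complete intersection?
\end{que}

Corollary \ref{cor:main} removes stability from the problem of listing the singularities, but the remaining condition is still global.

\begin{que}
Is there a local characterization, up to a smooth factor, of the singularities of klt Fano limits of smooth complete intersections? Does Corollary \ref{cor:main} extend to points where the hyperplane class is not Cartier?
\end{que}

\appendix

\section{K-stability of a Pfaffian pair}\label{app}

Let $M=(M_{ij})$ be a $2\times3$ matrix of variables, let $z=(z_1,z_2,z_3)$, and put
\[
R=\CC[M,z]/(2\times2\text{ minors of }M,\ Mz),\qquad V=\Spec R .
\]
We use the grading $\deg M_{ij}=1$, $\deg z_j=2$. Multiplying all degrees by the same integer does not affect stability.

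\subsection{The cone}

\begin{lem}\label{lem:pfaffian}
The variety $V$ is a klt cone of dimension six. It is a limit of affine spaces with limit coordinates $M_{ij}$. It is not a complete intersection at $o$, and its smooth locus is simply connected. The part of $R$ of degree $i$ in $M$ and degree $j$ in $z$ has dimension $\frac12(i+1)^2(j+1)(i+j+2)$.
\end{lem}

\begin{proof}
Let $M_1$ and $M_2$ be the rows of $M$. The Pl\"ucker ring of $\mathrm{Gr}(2,5)$ is
\[
\CC[\tau,M,z]/(\tau z-M_1\times M_2,\ Mz).
\]
Give $\tau$ degree zero. This ring is flat over $\CC[\tau]$, and it becomes $\CC[\tau^{\pm1}][M]$ after inverting $\tau$. Modulo $\tau$ it is $R$, the coordinate ring of a Schubert divisor. So $R$ is a Gorenstein domain of dimension six.

The substitution $M_{ij}=\lambda_i\mu_j$ identifies $R$ with the ring of invariants of $\CC[\lambda,\mu,z]/(\mu\cdot z)$ under the $\Gm$-action with weights $(1,-1,0)$. This gives the dimension formula. It also shows that $V$ is normal with rational singularities \cite{Bou87}. Being Gorenstein, $V$ is klt.

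At $o$, the variety $V$ has codimension three in $\A^9$ and needs five equations, so it is not a complete intersection. The open set $\{M\ne0\}$ is a vector bundle over $\bigl((\A^2\setminus0)\times(\A^3\setminus0)\bigr)/\Gm$, which is simply connected. Hence the smooth locus of $V$ is simply connected. Since $V$ is a cone, the same holds locally at $o$.
\end{proof}

The chart $\{M_{11}\ne0\}$ is $\Gm\times\A^5$, with coordinates $M_{11},M_{12},M_{13},M_{21},z_2,z_3$. The generator $\Omega$ of the canonical module has degree six by Lemma \ref{lem:gor}. Up to a constant, it is therefore
\begin{equation}\label{eq:Omega}
\Omega=M_{11}^{-2}\,dM_{11}\wedge dM_{12}\wedge dM_{13}\wedge dM_{21}\wedge dz_2\wedge dz_3 .
\end{equation}

Put $y_j=M_{1j}z_j$, so that $y_1+y_2+y_3=0$, and let $t=y_2/y_3$. A five-dimensional torus $T$ acts on $V$ by $M_{ij}\mapsto\lambda_i\mu_jM_{ij}$ and $z_j\mapsto\nu\mu_j^{-1}z_j$. The functions
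\begin{equation}\label{eq:coords}
M_{11},\ M_{12},\ M_{13},\ M_{21},\ y_3,\ t
\end{equation}
identify $V$ birationally and equivariantly with $T\times\PP^1$. The group $\mathfrak S_2\times\mathfrak S_3$ also acts on $V$: the first factor permutes the rows, and the second permutes the columns together with the $z_j$. The factor $\mathfrak S_3$ acts on $\PP^1$ without a common fixed point.

\subsection{The stability region}

Let $P=\prod_{i,j}M_{ij}$ and $Q=z_1z_2z_3$. Let $F=Q+G(M)$, where $G$ is a general sextic form. All three functions have degree six. We put
\[
\Delta(b,c)=b\dv P+c\dv F .
\]

\begin{lem}\label{lem:ss}
The pair $(V,\Delta(0,\frac7{15}))$ is K-semistable.
\end{lem}

\begin{lem}\label{lem:cy}
If $0<b<\frac13$, then $A_{\Delta(b,1-b)}(w)>0$ for every nontrivial $w$.
\end{lem}

Both proofs use the boundary $\Delta_0=\frac13\dv P+\frac23\dv Q$. On $V$ we have $PQ^2=(M_{21}/M_{11})^3(y_1y_2y_3)^2$. So \eqref{eq:Omega} gives, up to sign,
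\[
\frac{\Omega^{\otimes3}}{PQ^2}=\frac{1}{t^2(1+t)^2}\Bigl(\frac{dM_{11}}{M_{11}}\wedge\frac{dM_{12}}{M_{12}}\wedge\frac{dM_{13}}{M_{13}}\wedge\frac{dM_{21}}{M_{21}}\wedge\frac{dy_3}{y_3}\wedge dt\Bigr)^{\otimes3}.
\]
In the coordinates \eqref{eq:coords}, $A_{\Delta_0}$ is thus the log discrepancy of a simple normal crossing pair on $(\PP^1)^5\times\PP^1$. Its boundary is the toric boundary of $(\PP^1)^5$, together with the fibers $t=0,-1,\infty$, each with coefficient $\frac23$. Consequently
\begin{equation}\label{eq:lc}
A_{\Delta_0}(w)\ge0,\quad\text{with equality only for weight valuations of }T .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:ss}]
Rescaling $z$ degenerates $\dv F$ to $\dv Q$. By Theorem \ref{thm:known}(v), it is enough to treat $\Delta=\frac7{15}\dv Q$. This pair is klt, because $V$ is klt, $(V,\Delta_0)$ is log canonical and $\Delta\le\frac7{10}\Delta_0$. We have $a(V,\Delta)=\frac{16}5$.

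Let $w$ be invariant under $T\rtimes(\mathfrak S_2\times\mathfrak S_3)$. Its restriction to $\CC(t)$ is $\mathfrak S_3$-invariant, and hence zero. So $w$ is a weight valuation of $T$. By symmetry, $w(M_{ij})=p$ and $w(z_j)=q$ for some $p,q\in\Q$ independent of the indices. From \eqref{eq:Omega} we get $A(w)=2p+2q$, so
\[
A_\Delta(w)=2p+\tfrac35q .
\]

In degree $\ell=i+2j$, Lemma \ref{lem:pfaffian} shows that $\xi=i/\ell$ is asymptotically distributed with density proportional to $\xi^2(1-\xi^2)$ on $[0,1]$. The mean of $\xi$ is $\frac58$, so the mean of $j/\ell$ is $\frac3{16}$. Hence
\[
\beta_\Delta(w)=2p+\tfrac35q-\tfrac{16}5\bigl(\tfrac58p+\tfrac3{16}q\bigr)=0 ,
\]
and Theorem \ref{thm:known}(iii) applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cy}]
Since $a(V,\Delta(b,1-b))=0$, the function $A_{\Delta(b,1-b)}$ is invariant under twisting. So we must show that the pair is klt on $V\setminus\{o\}$.

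The function $F$ is a general member of the linear system $\mathfrak d$ spanned by $Q$ and the sextics in $M$. Its coefficient $1-b$ is smaller than one. By Bertini's theorem on an equivariant log resolution of $\dv P$ and $\mathfrak d$, it suffices to prove
\[
A(w)-b\,w(P)-(1-b)\,w(\mathfrak d)>0
\]
for nontrivial $w$, where $w(\mathfrak d)=\min\bigl(w(Q),\,6\min_{i,j}w(M_{ij})\bigr)$. The left side equals
\[
A_{\Delta_0}(w)+\bigl(\tfrac13-b\bigr)\bigl(w(P)-w(\mathfrak d)\bigr)+\tfrac23\bigl(w(Q)-w(\mathfrak d)\bigr),
\]
and each term is nonnegative.

Suppose that all three terms vanish. By \eqref{eq:lc}, $w$ is a weight valuation of $T$, so $w(y_1)=w(y_2)=w(y_3)$. The vanishing of the second term forces all the $w(M_{ij})$ to have a common value $p$. So the $w(z_j)$ are equal, and the vanishing of the third term gives $w(z_j)=2p$. Thus $w$ is trivial.
\end{proof}

\begin{prop}\label{prop:triangle}
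Let $b$ and $c$ be rational numbers with $b>0$, $b+c<1$ and $c>\frac7{15}+\frac35b$. Then $(V,\Delta(b,c))$ is K-stable.
\end{prop}

\begin{proof}
For fixed $w$, the function
\[
\beta_{\Delta(b,c)}(w)=A(w)-b\,w(P)-c\,w(F)-6(1-b-c)\,S(w)
\]
is affine in $(b,c)$. The inequalities describe the open triangle with vertices $(0,\frac7{15})$, $(0,1)$ and $(\frac13,\frac23)$. For nontrivial $w$, the function is nonnegative at the first vertex by Lemma \ref{lem:ss}. It is positive on the open opposite side by Lemma \ref{lem:cy}. So it is positive inside the triangle, and Theorem \ref{thm:known}(i) applies.
\end{proof}

\end{document}
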